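# Spectral gap for groups of affine transformations of finite-volume homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Lambda$ be a lattice in an arbitrary connected Lie group $G$. We prove that a countable group of affine transformations of $G/\Lambda$ has a spectral gap if and only if it is strongly ergodic. This was conjectured by Bekka and Guivarc'h, who proved it for nilmanifolds. We extend their reduction to the maximal torus to all $G$, and obtain a complete algebraic criterion for spectral gap when $G$ has no compact simple quotient. The criterion gives a negative answer to their question on amenable factors.

## 1. Introduction

Let $G$ be a connected Lie group, $\Lambda$ a lattice in $G$, and $\mu$ the invariant probability measure on $X=G/\Lambda$. An *affine transformation* of $X$ is a map $g\Lambda\mapsto a\,\alpha(g)\Lambda$, where $a\in G$, $\alpha\in\operatorname{Aut}(G)$ and $\alpha(\Lambda)=\Lambda$. Let $H$ be a countable group of such maps.

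The action has a *spectral gap* if $L^2_0(X)$ has no almost invariant vectors, that is, no unit vectors $\xi_n$ with $\|h\xi_n-\xi_n\|\to0$ for all $h\in H$. It is *strongly ergodic* if $\mu(hB_n\triangle B_n)\to0$ for all $h$ forces $\mu(B_n)(1-\mu(B_n))\to0$. A spectral gap implies strong ergodicity. For general actions the converse fails [S2].

### Previous results

Bekka and Guivarc'h [BG1] treated nilpotent $G$. They showed that $H$ has a spectral gap if and only if it has one on the maximal torus factor, and that this holds if and only if there is no non-trivial invariant torus factor on which its linear part is virtually abelian. This was extended to solenoids in [BF], and to automorphisms of $S$-adic nilmanifolds in [BG2].

For non-compact simple $G$ with finite centre, the criterion is non-amenability of the closure of $H$ [FS, Theorem 6.10]; see also [Sh]. For translation actions on groups, strong ergodicity is equivalent to (local) spectral gap [AE, BISG]. Dense subgroups of compact simple groups generated by algebraic elements have a spectral gap [BoG, BdS]. Euclidean isometries are treated in [LV, BI].

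In [BG1, §1], Bekka and Guivarc'h raised two problems for general $G$.

1. They conjectured that spectral gap and strong ergodicity are always equivalent.
2. They asked whether an action without spectral gap must have a non-trivial homogeneous factor on which $H$ has amenable closure.

We settle both.

### New results

**Theorem A.** *For every connected Lie group $G$, every lattice $\Lambda$ and every countable group $H$ of affine transformations of $G/\Lambda$, the action has a spectral gap if and only if it is strongly ergodic.*

To describe the obstructions, pass to the universal cover. From now on $G$ is simply connected. Let $\Gamma$ be the countable group of all lifts to $G$ of elements of $H$. It contains $\Lambda$, acting by right translations. Each $\gamma\in\Gamma$ satisfies
$$\gamma(gxg')=\beta_\gamma(g)\,\gamma(x)\,\alpha_\gamma(g'),$$
where $\alpha,\beta:\Gamma\to\operatorname{Aut}(G)$ are homomorphisms that agree modulo inner automorphisms. The group $\alpha(\Gamma)$ preserves $\Lambda$. The map $\beta$ factors through $H$, and $H\ltimes_\beta G$ acts on $X$. Actions of $H$ on Lie algebras are always through $\beta$.

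Fix a Levi decomposition $G=(S\times K)\ltimes R$, with $K$ compact and $S$ without compact factors. By theorems of Auslander and Borel, the image $\Lambda_S$ of $\Lambda$ in $S$ is a lattice [Ra, 8.24 and Ch. V]. There is a canonical decomposition $S=\prod S_j$ into *blocks* such that each $\Lambda_S\cap S_j$ is an irreducible lattice in $S_j$. The group $H$ permutes the blocks, viewed in $G/R$.

Let $S^G$ be the normal closure of $S$, and put
$$E=G/S^G[R,R]=K\ltimes V,$$
where $V$ is a vector group. Then $\Gamma$ acts affinely on $E$ and on $K$. Let $\mathcal F$ be the real span of the following functions on $E$:
$$1,\qquad \ell_\chi(kv)=\chi(v),\qquad kv\mapsto\chi(k^{-1}wk)\qquad(\chi\in V^*,\ w\in V).$$
This finite-dimensional space is invariant under left and right translations. Since Levi subgroups are conjugate, it is invariant under all affine maps. Consider three conditions.

* **(S)** For each block $S_j$, the image in $\operatorname{Aut}(S_j)$ of its stabilizer in $H$ has non-amenable closure.
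* **(K)** The action of $\Gamma$ on the compact group $K$ has a spectral gap.
* **(V)** No finite-index subgroup of $\Gamma$ has a common eigenvector in $(\mathcal F/\mathbb R)\otimes\mathbb C$.

One case below needs an auxiliary hypothesis. Let $\Gamma^0\le\Gamma$ be the preimage of the identity component of the closure of $\Gamma$ in the compact group $\operatorname{Aff}(K)$. The closure $C$ of the image of $[\Gamma^0,\Gamma^0]$ is connected and semisimple. We say that $(\star)$ holds if the translation action of $[\Gamma^0,\Gamma^0]$ on $C$ has a spectral gap.

**Theorem B.**

1. *$H$ has a spectral gap on $X$ if and only if (S) holds and $\Gamma$ is strongly ergodic on $E$.*
2. *A spectral gap implies (S), (K) and (V).*
3. *Conversely, (S), (K) and (V) imply a spectral gap, provided that $K$ acts trivially on $V$ or that $(\star)$ holds.*

Part 1 holds for all $G$ and extends the reduction to the maximal torus. If $K=1$, then $E=G/[G,G]$ and $\mathcal F/\mathbb R=V^*$, so parts 2 and 3 give a complete classification.

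**Corollary C.** *Suppose that $G$ has no compact simple quotient. Then $H$ has a spectral gap on $G/\Lambda$ if and only if (S) holds and no finite-index subgroup of $H$ has a common eigenvector in $(\mathfrak g/[\mathfrak g,\mathfrak g])^*\otimes\mathbb C$.*

We do not decide when (K) holds. This includes the open spectral gap conjecture for dense subgroups of compact semisimple Lie groups. That conjecture would also make $(\star)$ automatic.

**Corollary D.** *The question on amenable factors has a negative answer.*

*Proof.* Let $W=\mathrm{PSL}_2(\mathbb R)$. Take a cocompact surface group in $W$ and a unitary character of it with infinite image. The graph $\Lambda$ of this character is a lattice in $W\times S^1$. Let $H$ be a countable dense subgroup of $W$. It acts trivially on $\mathfrak g/[\mathfrak g,\mathfrak g]=\mathbb R$, so it has no spectral gap by Corollary C.

Let $Y$ be any non-trivial measurable $H$-factor. By continuity it is a $W$-factor, and it is ergodic because $W\Lambda$ is dense. By the Howe–Moore theorem, $W$ embeds as a closed subgroup of $\operatorname{Aut}(Y)$. If $H$ were dense in an amenable locally compact group acting continuously on $Y$, that group would map continuously to $W$ with dense image. Then $W$ would be amenable, which is false. ∎

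The proofs rest on two new tools. Proposition 3.2 is a Mautner phenomenon for almost invariant vectors, proved by passing to a nilpotent tangent cone. Proposition 4.2 uses maximal functions to enlarge almost invariant sets of small measure.

## 2. Preliminaries

### Strong ergodicity

Measure spaces are standard and actions are nonsingular. Convergence in measure refers to any equivalent probability measure. Two sequences are *equivalent*, written $f_n\sim g_n$, if $f_n-g_n\to0$ in measure.

A uniformly bounded sequence is *asymptotically invariant* (a.i.) under a group if $f_n\circ\gamma\sim f_n$ for each element $\gamma$. An action of a countable group is strongly ergodic if every a.i. sequence is equivalent to a sequence of constants. This property passes to factors. We use three standard facts.

**(F1)** An action on a non-atomic space with amenable orbit equivalence relation is not strongly ergodic [CFW, S1]. This applies to actions of amenable groups.

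**(F2)** If a Lie group $Q$, possibly discrete, acts freely and properly, then every $Q$-a.i. sequence is equivalent to a $Q$-invariant one. Indeed, write the space measurably as $Y\times Q$ and integrate against a probability density on $Q$. In particular, $H$ is strongly ergodic on $X$ if and only if $\Gamma$ is strongly ergodic on $G$.

**(F3)** If $\Delta$ is strongly ergodic on $\Omega$ and acts trivially on $Y$, then every a.i. sequence on $Y\times\Omega$ is equivalent to one depending only on $Y$. Indeed, every subsequence has a further subsequence that is a.i. on almost every fibre.

**Lemma 2.1.** *Let $\Delta$ act strongly ergodically on $\Omega$, and let $\Delta_1\lhd\Delta$ have amenable quotient. Then $\Omega$ is a countable union of $\Delta_1$-invariant sets of positive measure, on each of which $\Delta_1$ is strongly ergodic.*

*Proof.* By (F1), the space of $\Delta_1$-ergodic components is atomic. The stabilizer of a component is strongly ergodic on it, since an a.i. sequence can be transported to the other components by coset representatives. So we may assume that $\Delta_1$ is ergodic.

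Fix an equivalent probability measure $\nu$ and a free ultrafilter $\omega$. Let $\mathcal A$ be the von Neumann algebra of $\Delta_1$-fixed elements of the ultrapower $L^\infty(\Omega)^\omega$. The weak limit of any element of $\mathcal A$ is constant. Hence the state $\lim_\omega\int f_n\,d\nu$ on $\mathcal A$ is independent of $\nu$, and is $\Delta$-invariant.

Suppose there are $\Delta_1$-a.i. sets $B_m$ with $\nu(B_m)\to t\in(0,1)$. Their indicators converge weakly to $t$. Any non-zero projection $(A_n)$ in $\mathcal A$ is therefore split by $(A_n\cap B_{m(n)})$ if $m(n)$ grows fast enough. Thus $\mathcal A$ is diffuse. Apply (F1) to the action of $\Delta/\Delta_1$ on a separable diffuse invariant subalgebra. A diagonal choice of representatives gives a non-trivial $\Delta$-a.i. sequence on $\Omega$, a contradiction. ∎

### Linear groups

Say that a group acts *amenably* on a finite-dimensional real vector space $M$ if its image has amenable closure. Equivalently, the Lie algebra of the Zariski closure of its image has no subalgebra $\mathfrak l\cong\mathfrak{sl}_2(\mathbb R)$ [Zi, §4.1]. This property is preserved by subquotients, extensions, duals and tensor products of modules. A discrete amenable linear group is virtually solvable, by the Tits alternative.

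In general, put $M^+=\sum\mathfrak lM$, the sum being over all such subalgebras $\mathfrak l$.

**Lemma 2.2.** *Let $H$ act linearly on $M$.*

(a) *$M^+$ is invariant, $H$ acts amenably on $M/M^+$, and $H$ preserves no probability measure on $\mathbb P((M^+)^*)$.*

(b) *If the action is irreducible, has Zariski-connected image and preserves a probability measure on $\mathbb P(M^*)$, then it is by similarities of a Euclidean norm.*

*Proof.* (a) Invariance is clear, and amenability follows from Levi's theorem. Stabilizers of probability measures on real projective spaces are algebraic [Zi, 3.2.4]. So an invariant measure is invariant under each $\exp\mathfrak l$. By Poincaré recurrence for unipotent elements, its support consists of functionals vanishing on every $\mathfrak lM^+=\mathfrak lM$. No non-zero functional on $M^+$ does so.

(b) This is Furstenberg's lemma [Zi, 3.2.2]. ∎

### Three cited theorems

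**(L1) Borel density** [Da]. An $\operatorname{Ad}(\Lambda)$-invariant subspace of $\mathfrak g$ is invariant under all Ad-unipotent elements of $G$. Hence it is invariant under $S$ and under the nilradical.

**(L2) Moore's theorem** [Mo]. In a unitary representation of a connected Lie group, a vector fixed by $\exp(\mathbb RY)$, with $\operatorname{ad}Y$ nilpotent, is fixed by the normal closure of $\exp(\mathbb RY)$.

**(L3) Strong spectral gap.** Let $L$ be connected semisimple with finite centre and no compact factors, and let $L_c$ be compact, connected and semisimple. Let $\Delta<L\times L_c$ be a lattice that projects to an irreducible lattice in $L$ and densely to $L_c$. Assume that $L_c=1$ or that $L$ is not simple. Then no simple factor of $L$ has almost invariant vectors in $L^2_0((L\times L_c)/\Delta)$.

For simple $L$, see [Be]. Otherwise, Margulis's arithmeticity and superrigidity theorems [Mg] show that the space is, up to finite covers, a factor of a congruence quotient. The congruence case is due to Burger–Sarnak and Clozel [BS, Cl], and finite covers are handled by [KM, Lemma 3.1]. See the introduction of [KS].

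## 3. Mautner phenomena for almost invariant vectors

In this section and the next, $H$ is any countable group.

The abelian case of the following lemma is the classical argument of Furstenberg and Burger [Bu]. The tensor trick is familiar from Serre's theorem on central extensions of Kazhdan groups.

**Lemma 3.1.** *Let $H$ act by automorphisms on a simply connected nilpotent Lie group $U$, preserving no probability measure on $\mathbb P((\mathfrak u/[\mathfrak u,\mathfrak u])^*)$. There are a finite set $F\subset H$ and $\varepsilon>0$ with the following property. In every unitary representation $\pi$ of $H\ltimes U$ without non-zero $U$-fixed vectors, every unit vector $\xi$ satisfies $\max_{h\in F}\|\pi(h)\xi-\xi\|>\varepsilon$.*

*Proof.* By taking direct sums, it suffices to exclude almost invariant vectors $\xi_n$ in a single separable representation $\mathcal H$ of this kind.

If $U$ is abelian, the spectral measures of the $\xi_n$ live on $\mathfrak u^*\setminus\{0\}$ and are almost invariant in total variation. A limit of their images in $\mathbb P(\mathfrak u^*)$ is invariant, a contradiction.

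Otherwise, let $Z\subset[U,U]$ be the last non-trivial term of the lower central series. By induction on the nilpotency class, we may assume that there are no $Z$-fixed vectors. Disintegrate over $\widehat Z\setminus\{1\}$, and put
$$\mathcal H=\int^\oplus\mathcal H_\chi\,dm(\chi),\qquad \mathcal K=\int^\oplus\mathcal H_\chi\otimes\overline{\mathcal H_\chi}\,dm(\chi).$$
On $\mathcal H$, the group $U$ acts fibrewise. Each $h\in H$ acts by unitaries $\mathcal H_\chi\to\mathcal H_{h\chi}$ multiplied by a positive Radon–Nikodym factor. Tensor these unitaries with their conjugates and keep the same factor. This gives a unitary representation of $H\ltimes(U/Z)$ on $\mathcal K$.

A non-zero $U$-fixed vector in $\mathcal K$ would give finite-dimensional subrepresentations of some $\mathcal H_\chi$. This is impossible, since $[U,U]$ acts trivially in such representations. On the other hand, the map
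$$(\xi_\chi)\longmapsto(\xi_\chi\otimes\overline{\xi_\chi}/\|\xi_\chi\|)$$
is equivariant, norm-preserving and Lipschitz. It produces almost invariant vectors in $\mathcal K$, contrary to the induction hypothesis. ∎

Thus, in any representation of $H\ltimes U$, almost invariant vectors for $H$ approach the subspace of $U$-fixed vectors.

**Proposition 3.2.** *Let $W$ be a connected simple Lie group, with arbitrary centre. Let $\beta:H\to\operatorname{Aut}(W)$ be an action that is not amenable on $\mathfrak w$, and let $\pi$ be a unitary representation of $H\ltimes W$. Then unit vectors $\xi_n$ that are almost invariant under $H$ are almost invariant under $W$.*

*Proof.* Put $\mathfrak v=\mathfrak w^+$. It contains the eigenspaces, for all non-zero eigenvalues, of some non-zero diagonalizable derivation. These generate an ideal, so $\mathfrak v$ generates $\mathfrak w$.

Fix a basis $Y_1,\dots,Y_d$ of $\mathfrak v$, and let $|g|$ be the associated Carnot–Carathéodory distance from $e$ to $g$. Consider the closed form
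$$q(\xi)=\sum_i\|d\pi(Y_i)\xi\|^2$$
on its maximal domain, and let $\mathcal L\ge0$ be the associated self-adjoint operator. Integration along horizontal paths gives
$$\|\pi(g)\xi-\xi\|\le|g|\,q(\xi)^{1/2}.\tag{1}$$
We first prove that the spectral measures of $\mathcal L$ at the $\xi_n$ are tight. Suppose they are not.

Let $\mathfrak u$ be the graded nilpotent Lie algebra of the filtration $\mathfrak w_1=\mathfrak v$, $\mathfrak w_{k+1}=\mathfrak w_k+[\mathfrak v,\mathfrak w_k]$. Let $U$ be its simply connected group. Since $\mathfrak u/[\mathfrak u,\mathfrak u]\cong\mathfrak v$, Lemmas 2.2 and 3.1 provide $F$ and $\varepsilon$ for $H\ltimes U$.

*Step 1: localization at one scale.* Put $B=\log(1+\mathcal L)$ and $B_h=\pi(h)B\pi(h)^{-1}$. Since $\mathfrak v$ is invariant, the forms $q$ and $q\circ\pi(h)^{-1}$ are comparable. By operator monotonicity of the logarithm, $B_h-B$ is bounded, say by $c_h$. Duhamel's formula gives $\|e^{isB_h}-e^{isB}\|\le c_h|s|$.

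Let $\theta\in C_c^\infty(\mathbb R)$ have $\|\theta\|_2=1$, and set $\xi_n(t)=\theta(B-t)\xi_n$. Then
$$\pi(h)\xi_n(t)-\xi_n(t)=\big(\theta(B_h-t)-\theta(B-t)\big)\pi(h)\xi_n+\theta(B-t)\big(\pi(h)\xi_n-\xi_n\big).$$
Plancherel's theorem in $t$ yields
$$\Big(\int\|\pi(h)\xi_n(t)-\xi_n(t)\|^2dt\Big)^{1/2}\le c_h\|\theta'\|_2+\|\pi(h)\xi_n-\xi_n\|.\tag{2}$$

By failure of tightness, there are $\kappa>0$ and, along a subsequence, $t_n\to\infty$ with $\|1_{[2t_n,\infty)}(B)\xi_n\|^2\ge\kappa$. Choose $\theta$ with $\sum_{h\in F}c_h^2\|\theta'\|_2^2<\kappa\varepsilon^2$. For large $n$ we have $\int_{t_n}^\infty\|\xi_n(t)\|^2dt\ge\kappa$. By (2), normalizing $\xi_n(t)$ for a suitable $t\ge t_n$ gives a unit vector $\eta_n$ with
$$\max_{h\in F}\|\pi(h)\eta_n-\eta_n\|\le\varepsilon.\tag{3}$$
The spectral support of $\eta_n$ for $\mathcal L$ lies in $[r_n^{-2},br_n^{-2}]$, where $r_n\to0$ and $b$ is fixed.

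*Step 2: the tangent cone.* Identify $\mathfrak w$ with $\mathfrak u$ by splitting the filtration, and let $\delta_r$ be multiplication by $r^k$ in degree $k$. The ball-box theorem [NSW] gives
$$|\exp Y|\asymp\sum_k\|Y^{(k)}\|^{1/k}$$
for small $Y$ with graded components $Y^{(k)}$. In particular, Haar measure is doubling on small balls.

Fix a free ultrafilter $\omega$. The sequences $(g_n)$ with $|g_n|=O(r_n)$ form a group $\mathcal G$. By the Campbell–Hausdorff formula,
$$(g_n)\longmapsto\exp_U\big(\lim_\omega\delta_{r_n}^{-1}\log g_n\big)$$
is an $H$-equivariant homomorphism of $\mathcal G$ onto $U$. Its kernel is given by $\lim_\omega|g_n|/r_n=0$.

The group $H\ltimes\mathcal G$ acts on the ultrapower of the Hilbert space. By (1), the vector $\eta=(\eta_n)$ is moved by at most $\sqrt b\,\lim_\omega|g_n|/r_n$ under $(g_n)$. So $\eta$ generates a continuous unitary representation $\mathcal K$ of $H\ltimes U$.

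We claim that $\mathcal K$ has no non-zero $U$-fixed vector. Let $\zeta=(\zeta_n)$ be fixed, with $\|\zeta_n\|\le1$, and let $\tau>0$. Since $\mathcal G$ fixes $\zeta$,
$$\lim_\omega\sup_{|g|\le\tau r_n}\|\pi(g)\zeta_n-\zeta_n\|=0.$$
Thus $\zeta$ is also represented by $\zeta_n'=\pi(\psi_n)\zeta_n$, where $\psi_n$ is the probability density proportional to $(\tau r_n-|g|)_+$. By doubling, $\|\psi_n(g^{-1}\cdot)-\psi_n\|_1\le c|g|/(\tau r_n)$ for large $n$. Hence $q(\zeta_n')^{1/2}\le c'/(\tau r_n)$, with $c'$ independent of $\tau$. It follows that
$$|\langle\eta_n,\zeta_n'\rangle|\le r_n\,q(\zeta_n')^{1/2}\le c'/\tau.$$
So $\eta$ is orthogonal to the invariant subspace of $U$-fixed vectors. As $\eta$ is cyclic, the claim follows. Now (3) contradicts Lemma 3.1, and tightness is proved.

*Step 3: conclusion.* By tightness and (1), the functions $\phi_n(g)=\langle\pi(g)\xi_n,\xi_n\rangle$ are equicontinuous. Any limit $\phi$ is continuous, positive definite and $\beta(H)$-invariant.

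Since $\beta(H)$ is unbounded, there are $h_k\in H$ and $Z_k\to0$ in $\mathfrak w$ with $\beta_{h_k}Z_k\to Y\ne0$. Then $\operatorname{ad}Y$ is nilpotent, and $\phi(\exp tY)=\lim\phi(\exp tZ_k)=1$. By (L2), $\phi\equiv1$. Thus $\phi_n\to1$ locally uniformly. ∎

## 4. Maximal functions

Let $Z$ be a Euclidean vector group, or a compact connected Lie group with a bi-invariant Riemannian metric. Write $m$ for Haar measure, $|z|$ for the distance to $e$, and $B_r$ for the open ball about $e$. Suppose that $Z$ acts on a probability space $(X,\mu)$ preserving the measure. For an integrable Borel function $u\ge0$, put
$$Mu(x)=\sup_{r>0}\frac1{m(B_r)}\int_{B_r}u(zx)\,dm(z).$$
Then $u\le Mu$ almost everywhere. The Hardy–Littlewood–Wiener maximal inequality states that
$$\mu\{Mu>\lambda\}\le c\|u\|_1/\lambda.\tag{4}$$
We also need a form of the reverse inequality of Stein [St].

**Lemma 4.1.** *Up to a null set, $O=\{Mu>\lambda\}$ contains a $Z$-invariant set $I$ with*
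$$\int_{O\setminus I}u\,d\mu\le c\lambda\,\mu(O),$$
*where $c$ depends only on $Z$ and its metric.*

*Proof.* Let $\rho(x)$ be the supremum of the $r\ge0$ such that $zx\in O$ for almost every $z\in B_r$. This function is measurable, and $\rho(zx)\le\rho(x)+|z|$. Since $Mu$ is lower semicontinuous along orbits, $\rho>0$ on $O$. Since small ball averages of $1_O$ converge to $1_O$ in $L^1$, we have $\{\rho>0\}=O$ up to a null set.

Put $I=\{\rho=\infty\}$. Spread the mass $u(x)$ uniformly over $B_{\rho(x)/2}\,x$. By Fubini's theorem and invariance of $\mu$,
$$\int_{O\setminus I}u\,d\mu=\int_{X\setminus I}\int_{\{z\,:\,|z|<\rho(zy)/2\}}\frac{u(zy)}{m(B_{\rho(zy)/2})}\,dm(z)\,d\mu(y).$$
Fix $y$ and put $r=\rho(y)$. On the inner domain, $|z|<r$ and $\rho(zy)/2>r/3$. In particular, that domain is empty unless $r>0$. If $r>0$, choose $w\in B_{2r}$ with $wy\notin O$. Since $B_r\subset B_{3r}w$, the inner integral is at most $\lambda\,m(B_{3r})/m(B_{r/3})\le c\lambda$. ∎

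**Proposition 4.2.** *Let $A$ be a simply connected Lie group with compact Levi subgroup. Let $H\ltimes A$ act on a probability space $(X,\mu)$ preserving the measure. If $H$ is strongly ergodic on $X$ and has no almost invariant vectors in $L^2_0(X)^A$, then $H$ has a spectral gap on $X$.*

*Proof.* Suppose that $\xi_n\in L_0^2(X)$ are almost invariant real unit vectors. Apply strong ergodicity to $\arctan\xi_n$. Since the $\xi_n$ are bounded in $L^2$, a subsequence converges in $L^1$ to a constant, which must be $0$. So $u_n=\xi_n^2$ satisfies
$$\int u_n\,d\mu=1,\qquad \|u_n\circ h-u_n\|_1\to0\quad(h\in H),\qquad u_n\to0\text{ in measure}.$$
It suffices to prove that the conditional expectations of $u_n$ on the $A$-invariant sets tend to $0$ in measure. Their square roots are then almost invariant unit vectors in $L^2(X)^A$ whose integrals tend to $0$, a contradiction.

Choose a finite-index normal subgroup $H_0\lhd H$ with Zariski-connected image in $GL(\mathfrak a)$. Refining the derived series of the radical gives an $H_0$-invariant series
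$$1=A_0\lhd A_1\lhd\dots\lhd A_k=A.$$
Each quotient is either compact semisimple or a vector group on which $H_0$ acts irreducibly.

Let $v_n$ and $\bar v_n$ be the conditional expectations of $u_n$ on the $A_i$-invariant and $A_{i+1}$-invariant sets, respectively. Assume that $v_n\to0$ in measure. We prove the same for $\bar v_n$. Put $Z=A_{i+1}/A_i$. The group $H_0\ltimes Z$ acts on the factor defined by the $A_i$-invariant sets, and $v_n$ is almost $H_0$-invariant in $L^1$.

*Case 1: $Z$ is a vector group, and $H_0$ preserves no probability measure on $\mathbb P(Z^*)$.* Lemma 3.1, applied to $\sqrt{v_n}$, shows that the $L^1$-distance from $v_n$ to the $Z$-invariant functions tends to $0$. Hence $\|v_n-\bar v_n\|_1\to0$.

*Case 2: all other quotients.* Now $H_0$ acts on $Z$ by similarities. This follows from Lemma 2.2(b), or from invariance of the Killing form. So $M$ commutes with $H_0$. By sublinearity and (4),
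$$(Mv_n)\circ h\sim Mv_n\qquad(h\in H_0).$$
View $Mv_n$ as a function on $X$, and put $F_n=\max_t(Mv_n)\circ t$. Here $t$ runs over coset representatives of $H_0$ in $H$, including $e$. Then $F_n\circ h\sim F_n$ for all $h\in H$.

By (4), there is $\lambda$ with $\mu\{F_n>\lambda/2\}\le1/2$ for all $n$. By strong ergodicity, $\min(F_n,\lambda)$ is equivalent to a sequence of constants, whose upper limit is at most $\lambda/2$. Hence the sets $O_n=\{Mv_n>\lambda\}$ have measure tending to $0$.

Lemma 4.1 gives $Z$-invariant sets $I_n$ with $\mu(I_n)\to0$ and
$$\int_{X\setminus I_n}\bar v_n=\int_{X\setminus I_n}v_n\le\int\min(v_n,\lambda)+c\lambda\mu(O_n)\longrightarrow0.$$
Thus $\bar v_n\to0$ in measure, which completes the induction. ∎

## 5. Proof of Theorem A

We return to the notation of §1. Suppose that $H$ is strongly ergodic on $X$, so that $\Gamma$ is strongly ergodic on $G$.

*Condition (S) holds.* Otherwise, let $L$ be the adjoint group of the product of the blocks in an $H$-orbit on which (S) fails. The closure $P$ of $\beta(H)$ in $\operatorname{Aut}(L)$ is amenable. The image of $\alpha(\Gamma)$ in $\operatorname{Aut}(L)$ is discrete, because it normalizes a lattice.

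Identify $L$ with $\operatorname{Aut}(L)^0$. Then $\Gamma$ acts on $L$ by $x\mapsto\beta_\gamma x\alpha_\gamma^{-1}$. So an open subset of the positive-dimensional manifold $P\backslash\operatorname{Aut}(L)$, with the right action of $\alpha(\Gamma)$, is a factor of $G$. This action is amenable [Zi, §4.3], contradicting (F1).

*There is a spectral gap on $S/\Lambda_S$.* Let $H_0\le H$ be the finite-index subgroup preserving every simple factor of $G/R$. Let $W$ be the product of the simple factors of $S$ on whose Lie algebras $H_0$ does not act amenably. By (S), each block contains a factor of $W$.

By Proposition 3.2, almost invariant vectors for $H$ in $L^2_0(S/\Lambda_S)$ are almost invariant under $W$. Lift them to the finite cover $\prod_jS_j/(\Lambda_S\cap S_j)$. A lattice in $S_j$ contains a finite-index subgroup of the centre, so (L3) applies to each factor. The vectors are therefore asymptotically independent of every coordinate. This is impossible for unit vectors of mean zero.

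Finally, put $A=K\ltimes R$. Then $L^2(X)^A=L^2(S/\Lambda_S)$, and Proposition 4.2 gives a spectral gap on $X$. The converse implication holds for every action. ∎

## 6. Proof of Theorem B

### 6.1. Necessity

Suppose that there is a spectral gap. Then (S) holds by §5, and $\Gamma$ is strongly ergodic on the factors $E$ and $K$ of $G$. Theorem A, applied to $K$, gives (K).

Strong ergodicity on $E$ implies (V). Indeed, suppose that $f\in\mathcal F\otimes\mathbb C$ represents a common eigenvector of a finite-index subgroup. The constants and the translates of $f$ span a space $\mathcal F'$ on which $\Gamma$ acts through a virtually solvable group. Evaluation gives an equivariant, non-constant, real-analytic map $E\to(\mathcal F')^*$. The image measure class is non-atomic, contradicting (F1).

This proves part 2 and the forward implication of part 1.

### 6.2. Reduction to a tower of torus bundles

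Both remaining implications assume (S), and in both (V) holds. We assume these two conditions from now on. By Theorem A, it suffices to show that $\Gamma$ is strongly ergodic on $G$. Keep $H_0$ and $W$ as in §5.

Let $N$ be the nilradical. Derivations of $\mathfrak g$ map $\mathfrak r$ into $\mathfrak n$, so the algebraic group $\operatorname{Aut}(\mathfrak g)$ acts on $\mathfrak r/\mathfrak n$ through a finite group. Since $\mathfrak g/\mathfrak n$ is reductive, $(\mathfrak r/\mathfrak n)^*$ embeds equivariantly in $\operatorname{Hom}(G,\mathbb R)\subset\mathcal F/\mathbb R$. Thus (V) forces $R=N$.

Let $J$ be the subgroup of all $g\in G$ such that $f_n(\cdot\,g)\sim f_n$ for every $\Gamma$-a.i. sequence on $G$. By (F2), it suffices to test this on sequences lifted from $X$.

**Step 1: the non-amenable part of $N$.** Let $U_0\le N$ be generated by $\exp(\mathfrak n^+)$, and let $U$ be its normal closure in $G$. Then $U$ is invariant under $\alpha(\Gamma)$ and $\beta(\Gamma)$, and $H$ acts amenably on $\mathfrak n/\mathfrak u$.

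The abelianization of $\mathfrak u_0$ is a quotient of $\mathfrak n^+$. By Lemmas 2.2 and 3.1, every a.i. sequence on $X$ is equivalent to its conditional expectation on the $U_0$-invariant sets. By (L2), the latter is $U$-invariant. Since $U$ is normal, its lift to $G$ is right invariant under $U\Lambda$, and hence under the closure. Therefore
$$\overline{U\Lambda}\subset J.$$

**Step 2: $W\subset J$.** Put $M=\mathfrak n/(\mathfrak u+[\mathfrak n,\mathfrak n])$. The map $\mathfrak g/\mathfrak n\to\operatorname{End}(M)$ is $H_0$-equivariant, and $H_0$ acts amenably on its target. So it vanishes on $\mathfrak w$. By semisimplicity, $W$ centralizes $N/U$.

Each simple factor of $W$ therefore maps to an $H_0$-invariant normal subgroup of $G/U$. By Proposition 3.2, applied to $L^2(X)^U$, every a.i. sequence is a.i. under left translation by the normal subgroup $WU$. By (F2), $W\subset J$.

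**Step 3: what remains of $N$.** Let $D$ be the identity component of $\overline{N\Lambda}$, and put $\Lambda_D=\Lambda\cap D$. The group $D$ is solvable [Ra, 8.24], and $\Lambda_D$ is a cocompact lattice in it. Since $\Lambda_S$ is discrete, $D=T\ltimes N$ for a torus $T\le K$, to which $\Lambda_D$ projects densely.

Auslander's theorem [Au] says that a cocompact lattice in $T'\ltimes N$, with $T'\le\operatorname{Aut}(N)$ compact, has finite image in $T'$. Hence $T$ centralizes $N$, and $D$ is nilpotent.

Let $\widehat U\subset J$ be the identity component of $\overline{U\Lambda_D}$. Both $D$ and $\widehat U$ are $\alpha(\Gamma)$-invariant. By (L1), they are normalized by $S$ and $N$. So $\bar D=D/\widehat U$ is a connected nilpotent group, and the image of $\Lambda_D$ is an $\alpha(\Gamma)$-invariant lattice in it. Let $\Gamma_1\lhd\Gamma$ be the kernel of the action $\alpha$ on $\bar D$.

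*Claim: $S$ acts trivially on $\bar D$, and $\Gamma/\Gamma_1$ is virtually solvable.*

Let $\mathfrak b$ be the abelianization of the Lie algebra of $\bar D$. The automorphisms trivial on $\mathfrak b$ form a unipotent group, so it suffices to consider the actions on $\mathfrak b$. By Malcev's theory, $\alpha(\Gamma)$ preserves a lattice in $\mathfrak b$.

The group $WN$ acts trivially on $\mathfrak b$. Hence $P=\overline{WN\Lambda}$ acts through a discrete group, and $P^0$ acts trivially. The image of $P$ in $S$ is closed, since $P\supset N$ and $K$ is compact. It is dense, since every block contains a factor of $W$. By (L1), $\mathfrak p\supset[\mathfrak s,\mathfrak p]+\mathfrak n\supset\mathfrak s$. So $S$ acts trivially.

On $M'=\mathfrak n/(\mathfrak u+[\mathfrak s+\mathfrak n,\mathfrak n])$, the group $\beta(H)$ acts amenably and normalizes the compact image of $G$. Therefore $\alpha(\Gamma)$ acts amenably on $M'$. The image of $\mathfrak n$ in $\mathfrak b$ is a quotient of $M'$, and the cokernel is a subquotient of $\mathfrak k$. So the image of $\alpha(\Gamma)$ in $GL(\mathfrak b)$ is amenable and discrete. This proves the claim.

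In particular, $S^G\subset S\widehat U$.

**Step 4: $S\subset J$.** Let $\Lambda_1=\Lambda\cap\Gamma_1$. Write $\lambda\in\Lambda_1$ as $ln$, with $l\in S\times K$ and $n\in N$. On the Lie algebra of $\bar D$, the element $l$ acts as the unipotent operator $\operatorname{Ad}(n)^{-1}$. Since $S$ acts trivially, this operator also lies in a compact group. So it is the identity.

Consequently $\lambda\mapsto n\widehat U$ is a homomorphism from $\Lambda_1$ to the centre of $\bar D$. For $\lambda\in\Lambda_2=[\Lambda_1,\Lambda_1]$, we get $n\in\widehat U$, and hence $l\in J$. Note that $\Lambda/\Lambda_2$ is virtually solvable.

Consider a block $S_j=W_j\times S_j'$, where $W_j=W\cap S_j\neq1$ and $S_j'\ne1$. Let $\Lambda^{(j)}$ consist of the elements of $\Lambda$ whose $S$-component lies in $S_j$. Choose a normal subgroup of $\Lambda^{(j)}$, contained in $\Lambda_2$ and with virtually solvable quotient, whose image in $K$ has connected semisimple closure $C_j$. The commutator subgroup of a suitable finite-index subgroup of $\Lambda^{(j)}\cap\Lambda_2$ will do. Its image $\Delta$ in $S_j\times C_j$ lies in $J$.

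Use bars for images in the adjoint group $\bar S_j\times\bar C_j$. By Margulis's normal subgroup theorem [Mg], $\bar\Delta$ projects onto an irreducible lattice in $\bar S_j$. The kernel of this projection is a quotient of a discrete subgroup of the amenable group $Z(S)KN$. Being linear, it is virtually solvable. Its closure is normal in $\bar C_j$, so it is trivial. Thus $\bar\Delta$ is a lattice to which (L3) applies.

By (F2) and the spectral gap of $\bar W_j$, the right action of $\bar\Delta$ on $\bar S_j'\times\bar C_j$ is strongly ergodic. By (F2) again, $\Delta$ and the centre of $S_j'\times C_j$ together act strongly ergodically on $S_j'\times C_j$. Apply Lemma 2.1. For translations on a connected Lie group, an ergodic component of positive measure is the whole group. So $\Delta$ itself is strongly ergodic on $S_j'\times C_j$.

The projection of $\Delta$ to $S_j'\times C_j$ lies in $J$, because $W_j\subset J$. Applying (F3) to the cosets of $S_j'\times C_j$ in $G$ gives $S_j'\subset J$. This completes Step 4.

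**The tower.** Let $D=D_1\supset D_2\supset\cdots$ be the preimages of the terms of the lower central series of $\bar D$, and put
$$Y_i=G/SD_i.$$
These are $\Gamma$-spaces, because $SD_i=S^GD_i$. We have $Y_1=K/T$, and $Y_2$ is a factor of $E$. For large $i$, $Y_i=G/S\widehat U$. Since $S\widehat U\subset J$, it suffices to prove strong ergodicity on every $Y_i$.

The right action of $D$ on $Y_i$ commutes with $\Gamma_1$. The group $\Gamma$ preserves a Radon measure on $Y_i$, since it acts isometrically on $K$ and $\alpha(\Gamma)$ preserves a lattice in $D/D_i$. By Malcev's theory,
$$\mathbb T_i=D_i/D_{i+1}(\Lambda\cap D_i)$$
is a torus. The space $Y_{i+1}/(\Lambda\cap D_i)$ is a principal $\mathbb T_i$-bundle over $Y_i$. By (F2), a.i. sequences on $Y_{i+1}$ may be taken on this bundle.

### 6.3. Proof of part 1

The next lemma is in the spirit of [HMV].

**Lemma 6.1.** *Let $\Delta$ act strongly ergodically on $\Omega$, preserving a $\sigma$-finite measure $m$. Suppose that the action lifts to a principal bundle over $\Omega$ and commutes with its structure group, a torus $\mathbb T$. Let $f_n=\sum_\xi f_{n,\xi}$ be the Fourier expansion of an a.i. sequence on the bundle, and let $\Xi\subset\widehat{\mathbb T}$.*

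*If $\sum_{\xi\in\Xi}|f_{n,\xi}|^2$ does not tend to $0$ in measure, then there are $\xi_n\in\Xi$ and an a.i. sequence $\varphi_n$ with $|\varphi_n|=1$ and $\varphi_n(xz)=\xi_n(z)\varphi_n(x)$ for $z\in\mathbb T$.*

*Proof.* By Marrakchi's theorem [Mr], strong ergodicity gives a local spectral gap. That is, there are a set $B$ of finite positive measure, a finite set $F\subset\Delta$ and a constant $\kappa$ such that
$$\Big\|f-\frac1{m(B)}\int_Bf\Big\|_{L^2(B)}\le\kappa\sum_{\gamma\in F}\|f\circ\gamma-f\|_{L^2(B)}\tag{5}$$
for all bounded $f$ on $\Omega$.

Choose a finite measure $\nu$ equivalent to $m$ and equal to $m$ on $B$. Lift it to the bundle using Haar probability on the fibres. Enumerate $\Delta=\{\gamma_k\}$ and put
$$e(f)=\sum_k2^{-k}\|f\circ\gamma_k-f\|_{L^2(\nu)}^2.$$
By orthogonality, $\sum_\xi e(f_{n,\xi})=e(f_n)\to0$.

The sequence $(\sum_\Xi|f_{n,\xi}|^2)^{1/2}$ is a.i. on $\Omega$. Along a subsequence it therefore tends in measure to a positive constant. So we can choose $\xi_n\in\Xi$ and a scalar multiple $\psi_n$ of $f_{n,\xi_n}$ with $\int_B|\psi_n|^2=m(B)$ and $e(\psi_n)\to0$.

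By (5), $|\psi_n|\to1$ in $L^2(B)$. Hence $|\psi_n|\to1$ in measure on each translate of $B$, and so on $\Omega$. Take $\varphi_n=\psi_n/|\psi_n|$, with any equivariant unimodular choice where $\psi_n=0$. ∎

We now show that, for $i\ge2$, strong ergodicity on $Y_i$ implies strong ergodicity on $Y_{i+1}$. The argument is an asymptotic version of Parry's commutator argument for nilmanifolds.

By Lemma 2.1, $Y_i$ is a countable union of components $\Omega$ on which $\Gamma_1$ is strongly ergodic. The connected group $D$ commutes with $\Gamma_1$, so it preserves each of them.

Take an a.i. sequence on the $\mathbb T_i$-bundle. If it is not equivalent to its fibrewise mean, Lemma 6.1 gives a $\Gamma_1$-a.i. unimodular sequence $\varphi_n$ over some $\Omega$, with non-trivial characters $\xi_n$.

Let $(g_n)$ be a bounded sequence in $D$. Since $D_i/D_{i+1}$ is central in $D/D_{i+1}$, the functions $\varphi_n(xg_n)\overline{\varphi_n(x)}$ descend to $\Omega$. They are a.i., so
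$$\varphi_n(\cdot\,g_n)\sim c_n\varphi_n$$
for scalars $c_n$ of modulus one. Consequently $\varphi_n(\cdot\,[g_n,g_n'])\sim\varphi_n$ for any two bounded sequences.

Since $i\ge2$, every element of $\mathbb T_i$ is represented by a product of a bounded number of commutators of elements from a fixed compact subset of $D$. Thus $\xi_n(z_n)\to1$ for every sequence $z_n\in\mathbb T_i$. But we can choose $z_n$ with $\xi_n(z_n)=-1$, a contradiction.

Hence strong ergodicity on $Y_2$ implies strong ergodicity on $G$. Since $Y_2$ is a factor of $E$, part 1 follows. ∎

### 6.4. Proof of part 3

Assume also (K). It remains to prove strong ergodicity on $Y_2$.

Let $Q\subset V^*$ be the subspace fixed by $\alpha(\Gamma_1)$. Every character of $\mathbb T_1$, pulled back to $N$, factors through $V$ and has the form $e^{i\chi}$ with $\chi\in Q$. Call $\chi$ its *frequency*. By the Lie–Kolchin theorem, (V) has the following consequence:

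**(V′)** A normal subgroup of $\Gamma$ with virtually solvable quotient fixes no non-zero element of $\mathcal F/\mathbb R$.

If $K$ acts trivially on $V$, then $\mathcal F/\mathbb R=V^*$, so $Q=0$. Then $N\subset D_2$, the space $Y_2$ is a factor of $K$, and we are done.

Now assume $(\star)$. Put $\Gamma_2=[\Gamma_1\cap\Gamma^0,\Gamma_1\cap\Gamma^0]$. It is normal in $\Gamma$, with virtually solvable quotient. For an isometric action on a compact connected manifold, an ergodic component of positive measure is the whole manifold. So Lemma 2.1, (K) and $(\star)$ show that $\Gamma_2$ is strongly ergodic on $K$ and on $C$. In particular, $C$ is transitive on $K$.

*Claim: let $\varphi_n$ be a unimodular $\Gamma_2$-a.i. sequence on $E$, with $\varphi_n(xv)=e^{i\chi_n(v)}\varphi_n(x)$ and $\chi_n\in Q$. Then $\chi_n\to0$.*

The proof adapts an idea of Lindenstrauss and Varjú [LV]: subtract two rotated copies of a large frequency.

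Let $\mathcal E$ be the space of right $V$-invariant functions in $\mathcal F$ with mean zero on $K$. It is a $C$-module without non-zero fixed vectors. For $\chi\in Q$ and $\gamma\in\Gamma_1$, the function
$$c_\chi(\gamma)=\ell_\chi\circ\gamma-\ell_\chi$$
is right $V$-invariant. Its mean is a homomorphism $\Gamma_1\to\mathbb R$, so $c_\chi(\Gamma_2)\subset\mathcal E$.

Let $\mathcal Z$ be the real span of the cocycles
$$\Gamma_2\times C\to\mathbb R,\qquad(\gamma,y)\mapsto c_\chi(\gamma)(y(k))\qquad(\chi\in Q,\ k\in K).$$
Write $z_\chi$ for the cocycle with $k=e$. Under right translation by $C$, the space $\mathcal Z$ is a quotient of $Q\otimes\mathcal E^*$. So it is finite-dimensional and has no non-zero fixed vectors.

Call a sequence $z_n\in\mathcal Z$ *null* if there are measurable $\psi_n:C\to S^1$ with
$$e^{iz_n(\gamma,y)}\psi_n(\gamma y)\overline{\psi_n(y)}\to1\quad\text{in measure, for all }\gamma\in\Gamma_2.$$
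Null sequences form a group, stable under termwise translation by arbitrary elements of $C$. Writing $\varphi_n(kv)=\varphi_n(k)e^{i\chi_n(v)}$ shows that $(z_{\chi_n})$ is null.

Let $\mathcal Z_0$ consist of the $z$ for which the constant sequence is null. Every sequence in $\mathcal Z_0$ is null, and the limit of a convergent null sequence lies in $\mathcal Z_0$. So $\mathcal Z_0$ is a closed $C$-invariant subgroup. The connected group $C$ fixes the discrete quotient of $\mathcal Z_0$ by its identity component. As no quotient module of $\mathcal Z$ has non-zero fixed vectors, $\mathcal Z_0$ is a linear subspace.

*Every null sequence tends to $0$ in $\mathcal Z/\mathcal Z_0$.* Otherwise, for a norm on this quotient, $\|z_n\|\ge\varepsilon>0$ along a subsequence. Since $\int_Cyz_n\,dy=0$ and $C$ is connected, there are $y_n\in C$ with $\|y_nz_n-z_n\|=\varepsilon$. Subtract suitable elements of $\mathcal Z_0$ from $y_nz_n-z_n$ and pass to a subsequence. We obtain a convergent null sequence whose limit is outside $\mathcal Z_0$, a contradiction.

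*The map $\chi\mapsto z_\chi+\mathcal Z_0$ is injective.* Suppose that $z_\chi\in\mathcal Z_0$. For a strongly ergodic action, the $S^1$-valued coboundaries form a closed set [S1]. So $e^{itz_\chi}$ is a coboundary for every real $t$. By the Moore–Schmidt theorem [MS], $z_\chi$ is then a measurable real coboundary.

The functions $c_\chi(\gamma)$, $\gamma\in\Gamma_2$, are therefore bounded in probability, and so bounded in the finite-dimensional space $\mathcal E$. The circumcentre of the orbit of $\ell_\chi$ in $\ell_\chi+\mathcal E$ is fixed by $\Gamma_2$. By (V′), $\chi=0$. This proves the claim.

Finally, take a $\Gamma$-a.i. sequence on the $\mathbb T_1$-bundle over $Y_1=K/T$. Apply Lemma 6.1 to $\Gamma_2$, together with the claim. For each $\varepsilon>0$, the part of the sequence with frequencies $\|\chi\|\ge\varepsilon$ tends to $0$ in measure. Its lift to $E$ is therefore a.i. under right translation by $V$. By (F2), it is equivalent to a sequence on $K$, and by (K) to a sequence of constants.

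So $\Gamma$ is strongly ergodic on $Y_2$, and §6.3 completes the proof. ∎
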